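\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newtheorem{settings}[theorem]{Settings}
\numberwithin{equation}{section}

\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}

\begin{document}
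\title[Amenability and gradings of Noetherian rings]{Amenability, zero divisors and gradings of Noetherian rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a group $G$ is amenable if and only if it is generated by the support of a Noetherian $G$-graded domain. For every amenable $G$, we construct such a ring which is a graded division ring with a commutative field as its identity component. It is a localization of the group algebra $k[F/[N,N]]$, where $G=F/N$ and $F$ is free. For every normal subgroup $N$, amenable quotient or not, and every field $k$, we show that this localization is hereditary and embeds in a division ring. In particular, $k[F/[N,N]]$ never has zero divisors. Finally, we prove the strong Atiyah conjecture over $\C$ for all groups $F/[N,N]$.
\end{abstract}

\maketitle

\section{Introduction}
Rings in this paper are associative with identity and need not be commutative. The words Noetherian and hereditary refer to both sides unless a side is named.

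Let $G$ be a group, written multiplicatively. A $G$-grading of a ring $R$ is an additive decomposition $R=\bigoplus_{g\in G}R_g$ with $R_gR_h\subset R_{gh}$. Its support is $\Supp(R)=\{g:R_g\neq0\}$. A nonzero graded ring in which all nonzero homogeneous elements are invertible is a \emph{graded division ring}.

The ascending chain condition limits the groups that can occur as supports. For commutative rings graded by finitely generated abelian groups, its effect was determined by Goto and Yamagishi \cite{GY}. Meng \cite{Meng} proved that a torsion-free abelian group is generated by the support of a commutative Noetherian ring exactly when it has finite rank. His examples are graded fields whose structure constants are independent indeterminates. He relates them to second cohomology, and points out the generalizations in which $G$ is nonabelian and the coefficient field is not central. This leads to the following question.

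\begin{question}\label{q:main}
Which groups $G$ are generated by the support of a Noetherian $G$-graded domain?
\end{question}

Some hypothesis such as being a domain is needed, as the next example shows.

\begin{example}
Let $G$ be generated by $g_1,\ldots,g_n$, and put $g_0=1$. Give the matrix unit $e_{ij}$ of $M_{n+1}(k)$ the degree $g_i^{-1}g_j$. This is a finite-dimensional $G$-graded algebra whose support generates $G$.
\end{example}

Group algebras of polycyclic-by-finite groups are Noetherian, and these are the only known Noetherian group algebras; see \cite{BBS}. In the other direction, Kropholler and Lorensen \cite{KL}, extending work of Bartholdi and Kielak \cite{BK}, showed that the support of a Noetherian graded division ring is amenable. Our first result says that amenability is the only obstruction.

\begin{theorem}\label{thm:A}
Let $G$ be a group and $k$ a field.
\begin{enumerate}
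\item (See Proposition \ref{prop:nec}) If $G$ is generated by the support of a right Noetherian $G$-graded domain, then $G$ is amenable.
\item (See Theorem \ref{thm:noeth}) If $G$ is amenable, then there is a $G$-graded division ring $S$ with $\Supp(S)=G$ which is a hereditary Noetherian domain. Its identity component is a purely transcendental extension field of $k$.
\end{enumerate}
\end{theorem}

Thus abelian groups of any rank, lamplighter groups and Grigorchuk's torsion group all occur.

The ring $S$ is explicit. Write $G=F/N$ with $F$ free, and let $N'=[N,N]$. Then $S$ is obtained from the group algebra $k[F/N']$ by inverting the nonzero elements of its commutative subalgebra $k[N/N']$. The main difficulty is to show that $S$ is a domain, which is Kaplansky's zero divisor problem for the torsion-free group $F/N'$. We solve it with no assumption on $G$.

\begin{theorem}[See Theorems \ref{thm:hered} and \ref{thm:embed}]\label{thm:B}
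Let $N$ be any normal subgroup of a free group $F$, and let $k$ be any field. Then $S$ is hereditary and embeds in a division ring. In particular, $k[F/N']$ is a domain and embeds in a division ring.
\end{theorem}

For group algebras in general, the second conclusion does not follow from the first \cite{MD}. An analytic form of the same argument gives the strong Atiyah conjecture for these groups; see \cite[Chapter 10]{Luck} for background.

\begin{theorem}[See Theorem \ref{thm:atiyah}]\label{thm:C}
Let $N$ be any normal subgroup of a free group $F$, and let $\Gamma=F/N'$. The kernel of any matrix over $\C[\Gamma]$, acting on $\ell^2(\Gamma)^n$, has integral von Neumann dimension.
\end{theorem}

So every group is the quotient, by an abelian normal subgroup, of a torsion-free group that satisfies both conjectures.

The earlier results that we know depend on the structure of $G$. For finite $G$, the ring $S$ is the generic crossed product division algebra of Rosset \cite{Ros} and Snider \cite{Sni}. For elementary amenable $G$, the absence of zero divisors follows from \cite{KLM} and the Atiyah conjecture from \cite{Lin}. Approximation arguments \cite{Schick,JZ} extend this to residually elementary amenable $G$. If $G$ is locally indicable, then so is $F/N'$, and \cite{JL} applies. We know of no earlier proof that covers even all amenable $G$; the zero divisor problem for torsion-free amenable groups is treated as open in \cite{BBS}. Global dimensions of crossed products over fields were studied in \cite{AR}, and McConnell and Pettit \cite{MP} proved that generic quantum tori are hereditary.

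The idea behind Theorem \ref{thm:B} is the following. Elements of $S$ act on functions on the Cayley graph of $G$, with one indeterminate for each edge. Give the indeterminates and the vertices random real heights, and consider the leading positions of the vectors in a kernel. A homogeneity of Pl\"ucker coordinates shows that the number of leading positions at a vertex is a fixed integer plus the divergence of a flow. The expected flow becomes $G$-invariant in the limit, so its divergence vanishes. Hence the density of leading positions is an integer. For finite $G$ this is a form of the classical determinant argument that the exponent of a central simple algebra divides its index. The averaging step is an instance of the mass transport principle \cite{BLPS}.

Section 2 proves the necessity of amenability. In Section 3 we define $S$, show by a cohomology computation that it is hereditary, and represent it by matrices. Section 4 contains the lemmas on leading positions and the integrality theorem. In Section 5 we deduce Theorem \ref{thm:B} and finish the proof of Theorem \ref{thm:A}. Section 6 proves Theorem \ref{thm:C}.

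\section{Amenability of support}
A ring $R$ satisfies the \emph{strong rank condition} if there is no embedding $R^{n+1}\to R^n$ of right modules for any $n$. Nonzero right Noetherian rings satisfy it, and a domain satisfies it if and only if it is right Ore. We use the following case of a theorem of Kropholler and Lorensen.

\begin{theorem}[\cite{KL}, Theorem A]\label{thm:KL}
A $G$-graded division ring with support $G$ satisfies the strong rank condition if and only if $G$ is amenable.
\end{theorem}

\begin{proposition}\label{prop:nec}
If $R$ is a right Noetherian $G$-graded domain whose support generates $G$, then $G$ is amenable.
\end{proposition}
\begin{proof}
Let $\Sigma$ be the multiplicative set of nonzero homogeneous elements. For $a,r\in\Sigma$, the right ideal $aR\cap rR$ is graded, and it is nonzero because $R$ is right Ore. So $ra'\in aR$ for some $a'\in\Sigma$. Treating homogeneous components one after another, we get the same for every $r\in R$. Thus $\Sigma$ is a right Ore set, and $R\Sigma^{-1}$ is a right Noetherian graded division ring. Its support is a subgroup containing $\Supp(R)$, so it is $G$. Now apply Theorem \ref{thm:KL}.
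\end{proof}

\section{Generic graded division rings and group cohomology}
\begin{settings}
From now on $k$ is a field, $F$ is the free group on a set $X$, and $N$ is a normal subgroup of $F$. We put
\[G=F/N,\qquad \Gamma=F/N',\qquad A=N/N'.\]
The group $A$ is free abelian, so the fraction field $K$ of $k[A]$ is purely transcendental over $k$.
\end{settings}

The set $k[A]\setminus\{0\}$ is stable under conjugation by $\Gamma$, so it is an Ore set in $k[\Gamma]$.

\begin{definition}
The \emph{generic graded division ring} of the presentation $G=F/N$ is
\[S=(k[A]\setminus\{0\})^{-1}k[\Gamma]=\bigoplus_{g\in G}K\gamma_g,\]
where $\gamma_g\in\Gamma$ is a lift of $g$.
\end{definition}

This is a $G$-graded division ring with support $G$ and identity component $K$, and it contains $k[\Gamma]$. The map $\gamma\mapsto\gamma^{-1}$ extends to an anti-automorphism of $S$, so it suffices to check ring-theoretic properties on one side.

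The next proof adapts Atiyah's obstruction to the existence of a connection \cite{At}.

\begin{theorem}\label{thm:hered}
The ring $S$ is hereditary.
\end{theorem}
\begin{proof}
Let $M,M'$ be left $S$-modules, and put $H=\Hom_K(M,M')$. The group $\Gamma$ acts on $H$ by conjugation, and $A$ acts trivially, so $H$ is a $G$-module. If $B_\bullet\to\Z$ is a free $\Z G$-resolution, then $B_\bullet\otimes_\Z M$, with the diagonal action, is a free $S$-resolution of $M$, since $\Z G\otimes M\cong S\otimes_KM$. Hence $\Ext^2_S(M,M')=H^2(G,H)$. The inflation-restriction sequence contains
\[H^1(F,H)\longrightarrow\Hom_G(A,H)\longrightarrow H^2(G,H)\longrightarrow H^2(F,H)=0.\]
So it suffices to extend each $G$-homomorphism $\psi:A\to H$ to a $1$-cocycle on $\Gamma$.

The rule $D(a)=a\psi(a)$, for $a\in A$, defines a $k$-derivation $k[A]\to H$. It extends to a derivation $D:K\to H$. Choose a $K$-basis $(m_i)$ of $M$, and define the $k$-linear map $\nabla:M\to M'$ by $\nabla(\sum\lambda_im_i)=\sum D(\lambda_i)(m_i)$. Then
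\begin{equation}\label{eq:leib}
\nabla(am)=a\nabla(m)+a\psi(a)(m)\qquad(a\in A,\ m\in M).
\end{equation}
As $\psi$ is equivariant, $\gamma\nabla\gamma^{-1}$ also satisfies \eqref{eq:leib} for every $\gamma\in\Gamma$. So $\xi(\gamma)=\nabla-\gamma\nabla\gamma^{-1}$ is $k[A]$-linear, and hence lies in $H$. Clearly $\xi$ is a $1$-cocycle. Applying \eqref{eq:leib} to $a^{-1}$ gives $\xi(a)=\psi(a)$ for $a\in A$.
\end{proof}

We now extend the Magnus embedding of $\Gamma$ to $S$. The Cayley graph of $G$ has edge set $E=G\times X$, where $(g,x)$ goes from $g$ to $gx$. The group $G$ acts freely on $E$ from the left. For $e=(g,x)$, write $\partial e=gx-g$ in the free abelian group $\Z^{(G)}$. For $\gamma\in F$, let $[g,\gamma]\in\Z^{(E)}$ be the $1$-chain of the path that starts at $g$ and spells $\gamma$. It depends only on the image of $\gamma$ in $\Gamma$, and
\[[g,\gamma\gamma']=[g,\gamma]+[g\gamma,\gamma'],\qquad\partial[g,\gamma]=g\gamma-g.\]
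The graph has fundamental group $N$, so $a\mapsto[1,a]$ identifies $A$ with the group of $1$-cycles.

Let $L=k(b_e:e\in E)$, where the $b_e$ are indeterminates permuted by $G$. We regard $K$ as a subfield of $L$ through $a\mapsto b^{[1,a]}$. Grade the polynomial ring $k[b_e]$ by $\Z^{(G)}$, giving $b_e$ the \emph{weight} $\partial e$. An element of $L$ is \emph{homogeneous} if it is a quotient of homogeneous polynomials, and its weight is then the difference of their weights. Elements of $K^*$ have weight $0$.

\begin{lemma}\label{lem:model}
There is an injective homomorphism $c\mapsto(c_{g,h})$ from $S$ to the ring of row- and column-finite $G\times G$ matrices over $L$, such that for each $c\in S$:
\begin{enumerate}
\item $c_{fg,fh}=f(c_{g,h})$ for all $f,g,h\in G$;
\item $c_{g,h}$ is zero or homogeneous of weight $h-g$;
\item each variable $b_e$ occurs in only finitely many entries.
\end{enumerate}
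\end{lemma}
\begin{proof}
Send $\gamma\in\Gamma$ to the matrix with entries $b^{[g,\gamma]}$ in the places $(g,g\gamma)$ and zeros elsewhere. This is multiplicative. A nonzero $\lambda\in k[A]$ goes to the invertible diagonal matrix with entries $g(\lambda)$, so the map extends to $S$. The element $c=\sum_h\lambda_h\gamma_h$ has entries
\[c_{g,gh}=g(\lambda_h)\,b^{[g,\gamma_h]}.\]
This gives injectivity, (1) and (2). Row $1$ involves finitely many variables and $G$ acts freely on $E$, so (3) follows from (1).
\end{proof}

\begin{lemma}\label{lem:local}
For a finite subset $X_0\subset X$, let $F_0=\langle X_0\rangle$ and $N_0=N\cap F_0$. Then $F_0/N_0'$ embeds in $\Gamma$, the generic graded division ring of $F_0/N_0$ embeds in $S$, and $\Gamma$ and $S$ are the directed unions of these images.
\end{lemma}
\begin{proof}
The Cayley graph of $F_0/N_0$ is a subgraph of that of $G$. So both $F_0/N_0\to G$ and $N_0/N_0'\to A$ are injective, which gives the embeddings. Every element of $\Gamma$ or of $S$ involves only finitely many generators.
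\end{proof}

\section{Lemmas on leading positions}
In this section $X$ is finite, so $G$ and $E$ are countable. Let $V=L^{(G)}$ be the space of finitely supported row vectors, a faithful right $S$-module by Lemma \ref{lem:model}. Fix $n$ and put $\Omega=G\times\{1,\ldots,n\}$. We call the elements of $\Omega$ \emph{positions}, and write $\epsilon_\omega$ for the standard basis of $V^n=L^{(\Omega)}$. The exterior power $\bigwedge^rV^n$ has the basis $\epsilon_B$, defined up to sign, where $B$ runs over the $r$-element subsets of $\Omega$.

\begin{definition}
Let $s=(s_e)_{e\in E}$ and $u=(u_\omega)_{\omega\in\Omega}$ be families of real numbers. The \emph{height} $\hgt f$ of a nonzero polynomial $f$ is the maximum of $\sum_e\alpha_es_e$ over the monomials $b^\alpha$ occurring in $f$. We set $\hgt(f/f')=\hgt f-\hgt f'$ and $\hgt0=-\infty$. For $v=\sum_Bv_B\epsilon_B\in\bigwedge^rV^n$, we set
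\[\hgt v=\max_B\Bigl(\hgt v_B+\sum_{\omega\in B}u_\omega\Bigr).\]
The parameters are \emph{generic} if they are linearly independent over $\Q$. In that case, for $v\neq0$, the maximum is attained at exactly one $B$, the \emph{leading set} of $v$. When $r=1$ we speak of the \emph{leading position}. For a subspace $U\subset V^n$, let $I(U)\subset\Omega$ be the set of leading positions of its nonzero vectors.
\end{definition}

Note that $-\hgt$ is a valuation of $L$. For generic parameters, elements with different leading sets have different heights, so the height of a sum of such elements is the largest of their heights.

In the next two lemmas, $L_0$ is the subfield generated over $k$ by a subset of the variables. We assume that the corresponding $s_e$, together with the $u_\omega$, are generic.

\begin{lemma}\label{lem:echelon}
\leavevmode
\begin{enumerate}
\item If $v_1,\ldots,v_r\in L_0^{(\Omega)}$ have distinct leading positions, then these form the leading set of $v_1\wedge\cdots\wedge v_r$, whose height is $\sum_i\hgt v_i$.
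\item If $Z\subset Y\subset L_0^{(\Omega)}$ are finite-dimensional subspaces, then $Y$ has a basis with distinct leading positions that contains a basis of $Z$. Every generator of the top exterior power of $Y$ has leading set $I(Y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Expand the product. The product of the leading terms is nonzero, and every other term has smaller height.

(2) For each position in $I(Y)$ choose a vector of $Y$ with this leading position, taking it in $Z$ when possible. These vectors are independent by (1). A vector of $Y$ whose coordinates in $I(Y)$ vanish is zero, so $\dim Y\leq|I(Y)|$. Likewise $\dim Z\leq|I(Z)|$. So the chosen vectors form the required basis, and the last claim follows from (1).
\end{proof}

\begin{lemma}\label{lem:lift}
Let $Z\subset Y$ be as above, and let $z$ generate the top exterior power of $Z$. Let $q\in\bigwedge^r(Y/Z)$ be nonzero, with a lift $\tilde q\in\bigwedge^rY$. Then $\hgt(z\wedge\tilde q)-\hgt z$ is the minimum of the heights of all lifts of $q$.
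\end{lemma}
\begin{proof}
Take a basis $z_1,\ldots,z_a,y_1,\ldots,y_c$ as in Lemma \ref{lem:echelon}(2), with the $z_i$ spanning $Z$. Different wedge products of basis vectors have different leading sets. There is a unique lift of the form $\sum_C\lambda_Cy_C$, where the $y_C$ are wedge products of the $y_j$. Its height is $\nu=\max_C(\hgt\lambda_C+\hgt y_C)$. Any other lift is obtained by adding multiples of basis products that contain some $z_i$, so its height is at least $\nu$. Finally, $z\wedge\tilde q=\sum_C\lambda_C\,z\wedge y_C$ has height $\hgt z+\nu$ by Lemma \ref{lem:echelon}(1).
\end{proof}

Now fix an $n\times m$ matrix $C$ over $S$, and let $J\subset V^n$ be the kernel of $v\mapsto vC$. We view $C$ as a matrix over $L$ with rows indexed by $\Omega$ and columns by $G\times\{1,\ldots,m\}$. Each column is a linear equation in finitely many coordinates.

For a finite set $\Lambda\subset\Omega$, let $J_\Lambda=J\cap L^\Lambda$. Let
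\[p_\Lambda=\sum_Bp_{\Lambda,B}\,\epsilon_B\]
be a generator of the top exterior power of $J_\Lambda$ whose coordinates are polynomials with no common factor. It is unique up to $k^*$. If $J_\Lambda=0$, then $p_\Lambda=1$.

\begin{lemma}\label{lem:weight}
There is $w_\Lambda\in\Z^{(G)}$ such that each nonzero $p_{\Lambda,B}$ is homogeneous of weight $\sum_{(g,i)\in B}g-w_\Lambda$.
\end{lemma}
\begin{proof}
Restrict $C$ to the rows in $\Lambda$, and choose a maximal independent set $H$ of columns. Up to signs and a common factor, the Pl\"ucker coordinate $p_{\Lambda,B}$ is the minor with rows $\Lambda\setminus B$ and columns $H$. By Lemma \ref{lem:model}(2), this minor is zero or homogeneous of weight
\[\sum_{(h,j)\in H}h-\sum_{(g,i)\in\Lambda}g+\sum_{(g,i)\in B}g.\]
Since $\Z^{(G)}$ is torsion-free, every factor of a homogeneous polynomial is homogeneous. So clearing denominators and removing the greatest common divisor changes all these weights by the same amount.
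\end{proof}

Next we choose the parameters at random. Fix $T=(T_1,\ldots,T_n)\in\R^n$. Let $s_e$ be uniform on $[0,1]$ and $u_{(g,i)}$ uniform on $[T_i,T_i+1]$, all independent. The parameters are almost surely generic, and their law is $G$-invariant.

By Lemma \ref{lem:echelon}, the leading set of $p_\Lambda$ is $B=I(J_\Lambda)$. Let $b^{\theta_\Lambda}$ be the highest monomial of $p_{\Lambda,B}$, so that $\theta_\Lambda$ is a random element of $\Z^{(E)}$. Both $B$ and $\theta_\Lambda$ take finitely many values and are determined by finitely many linear inequalities in the parameters. In contrast, $w_\Lambda$ is not random. Limits over $\Lambda$ will be taken along the directed set of all finite subsets of $\Omega$.

\begin{lemma}\label{lem:conv}
For each edge $e$, the limit $\bar\theta(e)=\lim_\Lambda\EE[\theta_\Lambda(e)]$ exists. Moreover, $\bar\theta(ge)=\bar\theta(e)$ for all $g\in G$.
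\end{lemma}
\begin{proof}
Let $L_0=k(b_{e'}:e'\neq e)$. Call a column of $C$ \emph{special} if $b_e$ occurs in it. There are finitely many special columns by Lemma \ref{lem:model}(3). Let $W\subset\Omega$ be the finite set of rows in which they have nonzero entries, and let $\pi$ be the restriction of vectors to $W$.

For $\Lambda\supset W$, let $Y_\Lambda\subset L_0^\Lambda$ be the solution space of the nonspecial equations, and let $Z_\Lambda=Y_\Lambda\cap\ker\pi$. The subspaces $\pi(Y_\Lambda)\subset L_0^W$ increase with $\Lambda$, so they equal a fixed subspace $\bar Y$ for all large $\Lambda$. We consider only such $\Lambda$. Let $U\subset L\otimes_{L_0}\bar Y$ be the solution space of the special equations, and let $r=\dim U$. Then $J_\Lambda$ is the preimage of $U$ in $L\otimes_{L_0}Y_\Lambda$. Choose a generator
\[q=\sum_{j=0}^Dq_jb_e^j,\qquad q_j\in\textstyle\bigwedge^r\bar Y,\]
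of $\bigwedge^rU$ whose coordinates are coprime in $L_0[b_e]$. It depends neither on $\Lambda$ nor on the parameters.

Let $z$ generate the top exterior power of $Z_\Lambda$, and let $\tilde q_j\in\bigwedge^rY_\Lambda$ lift $q_j$. Then $\sum_j(z\wedge\tilde q_j)b_e^j$ generates the top exterior power of $J_\Lambda$. It is the image of $q$ under an injective linear map defined over $L_0$, so its coordinates are coprime in $L_0[b_e]$. By Gauss's lemma, so are those of $p_\Lambda$. Hence the two generators differ by a factor in $L_0^*$.

Fix generic values of all parameters except $s_e=\sigma$, and put $\Phi_\Lambda(\sigma)=\hgt p_\Lambda$. By Lemma \ref{lem:lift},
\[\Phi_\Lambda(\sigma)=\kappa_\Lambda+\max_{j:\,q_j\neq0}\bigl(\nu_\Lambda(q_j)+j\sigma\bigr),\]
where $\kappa_\Lambda$ does not depend on $\sigma$, and $\nu_\Lambda(q_j)$ is the minimal height of a lift of $q_j$ to $\bigwedge^rY_\Lambda$. Enlarging $\Lambda$ allows more lifts, so $\nu_\Lambda(q_j)$ is nonincreasing in $\Lambda$. Restriction to $W$ does not increase heights, so $\nu_\Lambda(q_j)\geq\hgt q_j>-\infty$. Thus each $\nu_\Lambda(q_j)$ converges. It follows that $\Phi_\Lambda(1)-\Phi_\Lambda(0)$, which lies in $[0,D]$, converges too.

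The function $\Phi_\Lambda$ is continuous and piecewise linear, with slope $\theta_\Lambda(e)$ for almost every $\sigma$. Therefore
\[\EE[\theta_\Lambda(e)]=\EE[\Phi_\Lambda(1)-\Phi_\Lambda(0)].\]
By dominated convergence, this tends to the same limit along every increasing sequence of finite sets exhausting $\Omega$. So $\bar\theta(e)$ exists. Finally, Lemma \ref{lem:model}(1) gives $\EE[\theta_{g\Lambda}(ge)]=\EE[\theta_\Lambda(e)]$, and we pass to the limit.
\end{proof}

\begin{definition}
The \emph{density} of $J$ is
\[\delta(J)=\sum_{i=1}^n\operatorname{Prob}\bigl((1,i)\in I(J)\bigr).\]
These events are measurable because $I(J)=\bigcup_\Lambda I(J_\Lambda)$.
\end{definition}

\begin{theorem}\label{thm:int}
The density $\delta(J)$ is an integer, and it does not depend on $T$. If $J\neq0$, then $\delta(J)\geq1$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:weight}, $\partial\theta_\Lambda=\sum_{(g,i)\in I(J_\Lambda)}g-w_\Lambda$. Comparing coefficients of the vertex $1$, we get
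\[\#\{i:(1,i)\in I(J_\Lambda)\}=w_\Lambda(1)+\sum_{x\in X}\bigl(\theta_\Lambda(x^{-1},x)-\theta_\Lambda(1,x)\bigr).\]
Take expectations and pass to the limit in $\Lambda$. The left side tends to $\delta(J)$. The edges $(x^{-1},x)$ and $(1,x)$ lie in the same $G$-orbit, so the sum on the right tends to $0$ by Lemma \ref{lem:conv}. Hence
\[\delta(J)=\lim_\Lambda w_\Lambda(1).\]
The numbers $w_\Lambda(1)$ are integers that do not depend on $T$, which proves the first claim.

If $J\neq0$, then $I(J)$ is almost surely nonempty. As $\Omega$ is countable, some $(g,i)$ lies in $I(J)$ with positive probability. By $G$-invariance, so does $(1,i)$.
\end{proof}

\section{Division rings and Noetherian $G$-graded rings}
We first show that density gives a rank for projective modules.

\begin{proposition}\label{prop:rank}
Suppose that $X$ is finite. To each finitely generated projective left $S$-module $P$ one can attach an integer $\rk P\geq0$, depending only on its isomorphism class, such that
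\[\rk S=1,\qquad\rk(P\oplus P')=\rk P+\rk P',\qquad\rk P\geq1\ \text{ if }P\neq0.\]
\end{proposition}
\begin{proof}
Write $P\cong S^n\eta$ for an idempotent matrix $\eta$. The subspace $V^n\eta$ is the kernel of $1-\eta$, and we put $\rk P=\delta(V^n\eta)$.

To see that this is well defined, suppose $S^n\eta\cong S^m\eta'$. There are matrices $\alpha=\eta\alpha\eta'$ and $\beta=\eta'\beta\eta$ with $\alpha\beta=\eta$ and $\beta\alpha=\eta'$. Consider the graph
\[J=\{(v,v\alpha):v\in V^n\eta\}=\{(v'\beta,v'):v'\in V^m\eta'\}\subset V^{n+m}.\]
It is the kernel of $\left(\begin{smallmatrix}1-\eta&\alpha\\0&-1\end{smallmatrix}\right)$, so Theorem \ref{thm:int} applies to it. The nonzero entries of $\alpha$, as a matrix over $L$, are translates of finitely many rational functions. Since $0\leq s_e\leq1$, their heights are bounded above by a constant $M$ that does not depend on the parameters.

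Choose $T_i=M+2$ on the first $n$ coordinates and $T_i=0$ on the last $m$. Then $\hgt(0,v\alpha)<\hgt(v,0)$ for every $v\neq0$. So $(v,v\alpha)$ has the same leading position as $v$, and $\delta(J)=\delta(V^n\eta)$. Exchanging the roles of the two blocks gives $\delta(J)=\delta(V^m\eta')$. As $\delta(J)$ does not depend on $T$, the two values agree.

Clearly $\rk S=\delta(V)=1$. The set of leading positions of an external direct sum is the disjoint union of those of its summands, which gives additivity. If $P\neq0$, then $V^n\eta\neq0$ because $V$ is faithful, and $\rk P\geq1$ by Theorem \ref{thm:int}.
\end{proof}

We recall Malcolmson's form of Cohn's description of homomorphisms to division rings.

\begin{theorem}[\cite{Mal}]\label{thm:mal}
Let $\rho$ assign a nonnegative integer to each rectangular matrix over a ring $R$. Suppose that $\rho$ vanishes on zero matrices, that $\rho(1)=1$, and that
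\[\rho(CD)\leq\min(\rho(C),\rho(D)),\qquad
\rho\begin{pmatrix}C&B\\0&D\end{pmatrix}\geq\rho\begin{pmatrix}C&0\\0&D\end{pmatrix}=\rho(C)+\rho(D)\]
whenever the sizes fit. Then there is a homomorphism from $R$ to a division ring under which every matrix $C$ has rank $\rho(C)$.
\end{theorem}

The passage from ranks of projective modules to ranks of matrices in the next proof follows Schofield \cite{Scho}.

\begin{theorem}\label{thm:embed}
For all $k$, $F$ and $N$, the ring $S$ embeds in a division ring. In particular, so does $k[F/N']$.
\end{theorem}
\begin{proof}
A directed union of rings that embed in division rings embeds in an ultraproduct of those division rings. So by Lemma \ref{lem:local} we may assume that $X$ is finite.

Regard an $n\times m$ matrix $C$ as a map $S^n\to S^m$ of left modules. Let $\rho(C)$ be the least value of $\rk P$ over the finitely generated projective modules $P$ through which $C$ factors. By Proposition \ref{prop:rank}, $\rho(C)=0$ exactly when $C=0$, and $\rho(1)=1$. The inequality for products is immediate, as is $\rho(C\oplus D)\leq\rho(C)+\rho(D)$.

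It remains to show that $\rho\left(\begin{smallmatrix}C&B\\0&D\end{smallmatrix}\right)\geq\rho(C)+\rho(D)$. Suppose this block matrix factors as
\[S^{n_1}\oplus S^{n_2}\xrightarrow{\ \alpha\ }P\xrightarrow{(\beta_1,\beta_2)}S^{m_1}\oplus S^{m_2}.\]
By Theorem \ref{thm:hered}, $P''=\beta_1(P)$ is projective. So $P\cong P'\oplus P''$, where $P'=\ker\beta_1$. The map $C$ factors through $P''$. Since $\alpha(S^{n_2})\subset P'$, the map $D$ factors through $P'$. Hence $\rk P=\rk P'+\rk P''\geq\rho(C)+\rho(D)$.

Theorem \ref{thm:mal} now gives a homomorphism from $S$ to a division ring. It is injective because $\rho(c)\geq1$ for every nonzero $c\in S$.
\end{proof}

\begin{theorem}\label{thm:noeth}
The hereditary domain $S$ is Noetherian if and only if $G$ is amenable.
\end{theorem}
\begin{proof}
Necessity follows from Theorem \ref{thm:KL}. Suppose that $G$ is amenable. Then the domain $S$ is right Ore by Theorem \ref{thm:KL}. Let $\mathfrak a$ be a nonzero right ideal. It is projective by Theorem \ref{thm:hered}, so it has a dual basis: there are $a_i\in\mathfrak a$ and homomorphisms $f_i:\mathfrak a\to S$ such that, for each $a\in\mathfrak a$, almost all $f_i(a)$ vanish and $a=\sum_ia_if_i(a)$.

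Fix a nonzero $a\in\mathfrak a$. For any nonzero $a'\in\mathfrak a$ we have $at=a't'$ with $t,t'\neq0$. So $f_i(a)=0$ implies $f_i(a')t'=0$, and then $f_i(a')=0$. Thus only finitely many $f_i$ are nonzero, and $\mathfrak a$ is finitely generated. The anti-automorphism of $S$ gives the left-hand statement.
\end{proof}

Every group has a free presentation, so Theorem \ref{thm:A} is proved. Following \cite{Meng}, call a class in $H^2(G,K^*)$ \emph{Noetherian} if the corresponding crossed product is Noetherian, where we now allow $G$ to act on the field $K$. Theorems \ref{thm:KL} and \ref{thm:noeth} give the following.

\begin{corollary}
A group $G$ is amenable if and only if $H^2(G,K^*)$ contains a Noetherian class for some field $K$ with a $G$-action.
\end{corollary}

Our construction uses the action of $G$ on $K$, and it does not settle the following question.

\begin{question}
Is there a finitely generated group $G$, not polycyclic-by-finite, such that $H^2(G,K^*)$ contains a Noetherian class for some field $K$ with trivial action?
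\end{question}

\section{Integrality of von Neumann dimensions}
In this section $k=\C$. We replace heights by Hilbert space norms, and the random parameters by a Haar-random point of $\T^E$, where $\T$ is the unit circle. Integrals over tori are taken with respect to Haar probability measure.

\begin{lemma}\label{lem:pot}
Let $H$ be a finite-dimensional Hilbert space. Let $q:\C\to\bigwedge^rH$ be a nowhere vanishing polynomial map of degree $D$ whose values are decomposable, and let $P(a)$ be the orthogonal projection onto the subspace represented by $q(a)$. Let $\mu$ be the measure on $\C$ with density $\pi^{-1}\|\partial P/\partial a\|^2_{HS}$ with respect to area. Then $\mu$ has mass $D$. For $z\in\T$ we have
\[\frac{d}{dt}\Big|_{t=0}\log\|q(\exp(t)z)\|=\int_\C\operatorname{Re}\frac{z}{z-a}\,d\mu(a),\]
and this function of $z$ has norm at most $D$ in $L^1(\T)$.
\end{lemma}
\begin{proof}
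The usual formula for the Fubini--Study form of the Grassmannian reads $\Delta\log\|q\|=2\|\partial P/\partial a\|_{HS}^2$. So $\mu$ is the Riesz measure of $\log\|q\|$. It has mass $D$ and a smooth density which is $O(|a|^{-4})$ at infinity. The function $\log\|q(z)\|-\int\log|z-a|\,d\mu(a)$ is bounded and harmonic, hence constant. Differentiating gives the formula. For $|z|=1$ we have
\[\operatorname{Re}\frac z{z-a}=\frac12+\frac{1-|a|^2}{2|z-a|^2}.\]
Up to sign, the last term is half a Poisson kernel. So this function of $z$ has $L^1$-norm at most $1$, and the bound follows.
\end{proof}

\begin{theorem}\label{thm:atiyah}
For every $n\times m$ matrix $C$ over $\C[\Gamma]$, the kernel of $C:\ell^2(\Gamma)^n\to\ell^2(\Gamma)^m$ has integral von Neumann dimension.
\end{theorem}
\begin{proof}
The dimension can be computed in any subgroup containing the supports of the entries. So by Lemma \ref{lem:local} we may assume that $X$ is finite.

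The matrix over $L$ attached to $C$ has Laurent polynomial entries. Substituting nonzero complex numbers $b_e$, all but finitely many of modulus $1$, gives a bounded operator $C(b)$ on $\ell^2(\Omega)$. Let $J(b)$ be its kernel and $P(b)$ the orthogonal projection onto $J(b)$. The entries of $P(b)$ are measurable in $b$, since $P(b)$ is the strong limit of $t(t+C(b)C(b)^*)^{-1}$ as $t\downarrow0$. Put
\[\tau(b)=\sum_{i=1}^nP(b)_{(1,i),(1,i)}.\]

For $b\in\T^E$, the map $\gamma\mapsto\gamma(b)$ is a unitary representation of $\Gamma$. The integral of $\gamma(b)_{1,1}$ over $\T^E$ is $1$ if $\gamma=1$, and $0$ otherwise. Sum the spectral measures of $C(b)C(b)^*$ at the vectors $\epsilon_{(1,i)}$ and average over $b$. The result has the same moments as the spectral measure of $CC^*$ for the von Neumann trace, so the two compactly supported measures agree. Comparing their atoms at $0$ gives
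\begin{equation}\label{eq:dim}
\dim_\Gamma\ker C=\int_{\T^E}\tau(b)\,db.
\end{equation}

\emph{Step 1: varying finitely many edges.} Let $E_1\subset E$ be finite. Fix the coordinates of $b$ outside $E_1$ in $\T$, and let the others form a variable $z\in(\C^*)^{E_1}$. Call a column special if it involves a variable from $E_1$, or has a nonzero entry in some row $(1,i)$. Let $W$ be the finite set consisting of the rows $(1,i)$ and all rows in which a special column has a nonzero entry.

Let $Y\subset\ell^2(\Omega)$ be the solution space of the nonspecial equations, and let $Z$ be the subspace of $Y$ of vectors vanishing on $W$. The orthogonal complement $H$ of $Z$ in $Y$ is finite-dimensional and contains every $\epsilon_{(1,i)}$. We have $J(z)=Z\oplus U(z)$, where $U(z)\subset H$ is cut out by the special equations. Let $r$ be the generic dimension of $U(z)$. There is a polynomial map $q:\C^{E_1}\to\bigwedge^rH$ with coprime coordinates, unique up to a constant factor, such that $q(z)$ spans $\bigwedge^rU(z)$ outside a proper algebraic subset. Its coordinates come from minors of the special equations, so its degree has a bound that does not depend on the fixed coordinates.

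\emph{Step 2: the flow.} For $b\in\T^E$ and $e\in E$, let $b^{e,a}$ be obtained from $b$ by replacing $b_e$ with $a$. Define
\[\theta_e(b)=\frac1\pi\int_\C\operatorname{Re}\frac{b_e}{b_e-a}\,\Bigl\|\frac{\partial}{\partial a}P(b^{e,a})\Bigr\|_{HS}^2\,d\operatorname{area}(a).\]
Apply Step 1 with $E_1=\{e\}$, in which case $q$ has no zeros. It shows that the derivative exists for all but finitely many $a$. By Lemma \ref{lem:pot} and the bound on degrees, the measurable function $\theta_e$ is integrable on $\T^E$. By Lemma \ref{lem:model}(1), its integral depends only on the $G$-orbit of $e$. Hence
\[f=\tau-\sum_{x\in X}\bigl(\theta_{(x^{-1},x)}-\theta_{(1,x)}\bigr)\]
is integrable and has the same integral as $\tau$.

\emph{Step 3: $f$ is a constant integer.} Apply Step 1 to any finite $E_1$ that contains all edges at the vertex $1$. The common zeros of the coordinates of $q$ have codimension at least $2$. So for each $e\in E_1$ and almost every $z\in\T^{E_1}$, the line through $z$ in the direction $e$ misses these zeros and is not contained in the exceptional subset. By Lemma \ref{lem:pot}, $\theta_e$ is then the derivative of $\log\|q\|$ at $z$ with respect to $\log|z_e|$.

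For $\lambda\in\C^*$, let $\lambda\cdot z$ be obtained by multiplying each $z_e$ by $\lambda^{(\partial e)(1)}$. Let $D_\lambda$ multiply the coordinates $(1,i)$ by $\lambda$ and fix the others. Lemma \ref{lem:model}(2) gives $J(\lambda\cdot z)=J(z)D_\lambda$. The operator $D_\lambda$ fixes $Z$ and preserves $H$. By the uniqueness of $q$,
\[q(\lambda\cdot z)=\chi(\lambda)\,q(z)\textstyle\bigwedge^rD_\lambda\]
for a scalar $\chi(\lambda)$ that does not depend on $z$. The function $\chi$ is an algebraic character of $\C^*$, so $\chi(\lambda)=\lambda^{-w}$ for some $w\in\Z$.

Put $\lambda=\exp(t)$, take logarithms of norms, and differentiate at $t=0$. The operator $\bigwedge^rD_\lambda$ contributes the sum of the diagonal entries at the positions $(1,i)$ of the projection onto $U(z)$. This sum is $\tau$, because $Z$ is orthogonal to the $\epsilon_{(1,i)}$. We obtain
\[\sum_{x\in X}\bigl(\theta_{(x^{-1},x)}-\theta_{(1,x)}\bigr)=\tau-w.\]
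Thus, once the coordinates outside $E_1$ are fixed, $f$ equals the same integer $w$ for almost all $z\in\T^{E_1}$. This holds for all sufficiently large finite $E_1$. By Kolmogorov's zero--one law, $f$ is almost everywhere equal to a single integer. By Step 2 and \eqref{eq:dim}, this integer is $\dim_\Gamma\ker C$.
\end{proof}

\end{document}
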